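\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\gl}{\lambda}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title{Vojta's inequality for varieties of maximal Albanese dimension in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over a function field of one variable in characteristic $p$, and suppose that $X$ has a generically unramified morphism to an abelian variety without isotrivial factors. We prove Vojta's main conjecture for $X$, by way of a truncated height inequality for separable points of arbitrary degree. We also prove the bound for greatest common divisors that Vojta's conjecture predicts on such an abelian variety, and we determine the divisors on it for which the counting function may be truncated at level one.
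\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $K$ be the function field of a smooth projective curve $\mc{C}$ over $k$ and let $K^s$ be a separable closure of $K$. Let $X$ be a smooth, projective, geometrically integral variety over $K$, with canonical class $K_X$, and let $h\geq 1$ be a height on $X(K^s)$ attached to an ample line bundle. For a finite separable extension $K'/K$ with different $\Diff_{K'/K}$, and for $x\in X(K^s)$, put
\[
d(K'):=\frac{\deg \Diff_{K'/K}}{[K':K]},\qquad d(x):=d(K(x)).
\]
Given a closed subscheme $W\subsetneq X$, extend it to a closed subscheme of a projective model of $X$ over $\mc{C}$. A point $x\in X(K^s)\setminus W$ pulls this subscheme back to a divisor $\sum_w n_w w$ on the curve with function field $K(x)$. For an integer $M\geq 1$ and a finite set $S$ of places of $K$, put
\[
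h_W(x):=\frac{\sum_w n_w}{[K(x):K]},\qquad
N_W^{(M)}(x):=\frac{\sum_w \min\{n_w,M\}}{[K(x):K]},\qquad
m_S(W,x):=\frac{\sum_{w\mid S} n_w}{[K(x):K]}.
\]
A change of model alters these functions by bounded amounts.

Vojta's main conjecture \cite{vojta}, formulated in characteristic zero, states that for a normal crossings divisor $D$ and $\ve>0$ one has
\begin{equation}\label{mainconj}
m_S(D,x)+h_{K_X}(x)\leq \ve h(x)+O(1)
\end{equation}
for all rational points $x$ outside a proper closed subset. Its $abc$ form \cite{vojtaabc} states that, outside such a subset,
\begin{equation}\label{abcconj}
h_{K_X+D}(x)\leq N^{(1)}_D(x)+\ve h(x)+d(x)+O(1)
\end{equation}
for points of bounded degree. In characteristic $p$, the Frobenius map produces counterexamples on varieties defined over a finite field. We therefore impose the following condition.

\begin{definition}
An abelian variety $A$ over $K$ (or over $K^s$) is {\bf traceless} if no abelian variety over $k$ admits a non-zero homomorphism to $A$ over $\ol{K}$.
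\end{definition}

Our main result is the following form of \eqref{abcconj}. A morphism is called generically unramified if its differential is injective at the generic point. No restriction is placed on its ramification, which may be wild, nor on the degree of the point $x$.

\begin{theorem}\label{mainthm}
Suppose that there is a generically unramified morphism $\pi:X\to A$ to a traceless abelian variety over $K$. Let $D$ be an effective divisor on $X$ and let $\ve>0$. Then there are constants $M$, $C$ and a closed subset $\Sigma\subsetneq X$ such that
\[
h_{K_X+D}(x)\leq N_D^{(M)}(x)+\ve h(x)+C\,(d(x)+1)\qquad\text{for all } x\in X(K^s)\setminus\Sigma.
\]
\end{theorem}

When $Z$ has codimension at least two, $h_Z$ is a generalized greatest common divisor. Silverman \cite{silvermangcd} observed that Vojta's conjecture, applied to a blow-up, predicts that it is small on an abelian variety. We prove this prediction for an arbitrary $Z$.

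\begin{theorem}\label{gcdthm}
Let $A$ be a traceless abelian variety over $K$, let $Z\subseteq A$ be a closed subscheme of codimension at least two and let $\ve>0$. Then there are a constant $C$ and a closed subset $\Sigma\subsetneq A$ such that
\[
h_Z(P)\leq \ve h(P)+C\,(d(P)+1)\qquad\text{for all } P\in A(K^s)\setminus\Sigma.
\]
\end{theorem}

\begin{remark}
Theorem \ref{mainthm} differs from \eqref{abcconj} in the level of truncation and in the coefficient of $d(x)$. Both differences are forced in characteristic $p$, and the hypothesis on the trace cannot be dropped.
\begin{enumerate}
\item The level $M$ must depend on $\ve$. Let $X$ be a non-isotrivial elliptic curve of positive rank and let $D=(0)$. Since $[p^n]^*D\geq p^nD$, for $p^n>M$ the points $P\in p^nX(K)$ satisfy
\[
h_D(P)-N_D^{(M)}(P)\geq (p^n-M)p^{-2n}h_D(P)-O(1).
\]
\item The coefficient of $d(x)$ cannot be an absolute constant. Let $X$ be a curve of genus at least two with traceless Jacobian. The points $x$ in the \'etale fibers of a separable map $X\to\mathbb{P}^1$ above $\mathbb{P}^1(K)$ satisfy $d(x)\leq c\,h_{K_X}(x)+O(1)$. Passing to the Frobenius twist $X^{(p^e)}$ multiplies $h_{K_X}(x)$ by $p^e$ and leaves $d(x)$ unchanged.
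\item Let $\mc{C}$ be a curve of genus two defined over $\mathbb{F}_p$, with an embedding $\iota$ over $\mathbb{F}_p$ into its Jacobian $A$, and let $\mathrm{Fr}$ be the Frobenius endomorphism of $A$. The points $P=\mathrm{Fr}^n\circ(\iota-\iota(v))\in A(K)$, with $v\in\mc{C}(\ol{\mathbb{F}}_p)$ and $n$ large, are Zariski dense. They satisfy $h_{\{0\}}(P)\geq p^n$ and $h(P)=O(p^n)$.
\end{enumerate}
\end{remark}

Over function fields of characteristic zero, Buium \cite{buium} proved an $abc$ theorem for abelian varieties, and Gao \cite{gaogcd} has recently proved gcd and $abc$ inequalities for them. In the same setting, Xie and Yuan \cite{xieyuan} and Gao \cite{gaobl} proved the geometric Bombieri--Lang conjecture for ramified covers of abelian varieties. The counterparts of our theorems for holomorphic curves are due to Yamanoi \cite{yamanoi1,yamanoi2} and to Noguchi, Winkelmann and Yamanoi \cite{nwy}. In characteristic $p$, height inequalities are known for curves (see \cite{kim}), and Hrushovski \cite{hrushovski} proved the Mordell--Lang conjecture together with an approximation theorem at a fixed place. Voloch \cite{voloch} bounded the proximity function on ordinary abelian varieties with a condition on the Kodaira--Spencer class, and Scanlon \cite{scanlon} gave a version of Buium's theorem. These results do not bound $h_Z$, which is a sum over all places, nor the height $h_{K_X}$ on a ramified cover of an abelian variety of dimension at least two.

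Since $m_S(D,x)\leq h_D(x)-N_D^{(M)}(x)+M\,\#S$ and $N_D^{(M)}\leq MN_D^{(1)}$, Theorem \ref{mainthm} has the following consequences. The second is the height form of the Lang--Vojta conjecture.

\begin{corollary}
Let $X$ and $D$ be as in Theorem \ref{mainthm}.
\begin{enumerate}
\item For each $\ve>0$ there is a closed subset $\Sigma\subsetneq X$ such that \eqref{mainconj} holds on $X(K')\setminus\Sigma$, for every finite separable extension $K'/K$ and every finite set $S$.
\item If $K_X+D$ is big, then $h(x)\leq C\,\big(N_D^{(1)}(x)+d(x)+1\big)$ for some $C$ and all $x\in X(K^s)$ outside a proper closed subset.
\end{enumerate}
\end{corollary}

If $P$ generates a Zariski dense subgroup of a traceless abelian variety, then by \cite[Theorem 1.1]{hrushovski} a proper closed subset contains only finitely many multiples of $P$. Theorem \ref{gcdthm} therefore gives an upper bound for the common divisors of elliptic divisibility sequences studied in \cite{silvermaneds}.

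\begin{corollary}
Let $E_1,E_2$ be non-isotrivial elliptic curves over $K$, and suppose that $(P_1,P_2)\in (E_1\times E_2)(K)$ generates a Zariski dense subgroup. Let $D_{nP_j}$ be the divisor on $\mc{C}$ along which $nP_j$ meets the zero section. Then
\[
\deg\gcd(D_{nP_1},D_{nP_2})=o(n^2)\qquad (n\to\infty).
\]
\end{corollary}

For rational points on $A$ itself, we can say exactly when one may take $M=1$. In the next statement, ``reduced'' refers to schemes over $K$.

\begin{theorem}\label{levelonethm}
Let $A$ be a traceless abelian variety with $A(K)$ Zariski dense, and let $D$ be an effective divisor on $A$. The following are equivalent.
\begin{enumerate}
\item[(a)] For each $\ve>0$, one has $h_D(P)\leq N_D^{(1)}(P)+\ve h(P)+O(1)$ for all $P\in A(K)$ outside a proper closed subset.
\item[(b)] For each $\gamma\in A(K)$, the pull-back of $D$ under $Q\mapsto\gamma+pQ$ is reduced.
\end{enumerate}
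\end{theorem}

Our theorems rest on three propositions. In each of them $\ve>0$ is given, and the assertion is that the inequality holds for some $C$ and for all separable points outside a proper closed subset. The first says that intersections of high multiplicity contribute little.

\begin{proposition}\label{multprop}
Let $X$ be as in Theorem \ref{mainthm} and let $W\subsetneq X$ be a closed subscheme. Then, for some $M$,
\[
h_W(x)-N_W^{(M)}(x)\leq \ve h(x)+C\,(d(x)+1).
\]
\end{proposition}

The second says that a subscheme of codimension two is met at few places.

\begin{proposition}\label{codimprop}
Let $A$ and $Z$ be as in Theorem \ref{gcdthm}. Then
\[
N_Z^{(1)}(P)\leq \ve h(P)+C\,(d(P)+1).
\]
\end{proposition}

The third deals with the ramification of $\pi$.

\begin{proposition}\label{canprop}
Let $X$ be as in Theorem \ref{mainthm}. Then
\[
h_{K_X}(x)\leq \ve h(x)+C\,(d(x)+1).
\]
\end{proposition}

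Adding Proposition \ref{multprop} for $W=D$ to Proposition \ref{canprop} gives Theorem \ref{mainthm}. Theorem \ref{gcdthm} follows from the inequality $h_Z\leq (h_Z-N_Z^{(M)})+MN_Z^{(1)}$, on applying Proposition \ref{multprop} to $X=A$ and then Proposition \ref{codimprop} with $\ve/M$ in place of $\ve$.

The separation of high from low multiplicities follows the pattern of \cite{yamanoi1,nwy}. Our use of jets follows Buium and Voloch \cite{buiumvoloch} and R\"ossler \cite{rossler}, and the reduction of an approximation problem to cosets goes back to \cite{hrushovski}. Proposition \ref{codimprop} uses an auxiliary section whose coefficients are $p^n$-th powers, in the manner of Stepanov's method \cite{bombieri}. The proofs proceed by contradiction and do not give effective constants.

\section{Notation and preliminaries}\label{prelim}

Throughout, $q$ stands for $p^n$ and $u^+:=\max\{u,0\}$. The letter $c$ denotes a positive constant that may change from line to line. We fix $t\in K\setminus K^p$. If a field $E$ has $p$-basis $t$, then $E=\bigoplus_{l<q}t^lE^q$ for every $q$. Such a field carries the Hasse derivatives $D^{(j)}$, which are $E^q$-linear for $q>j$ and satisfy $D^{(j)}t^l=\binom{l}{j}t^{l-j}$.

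We use freely the theorems of Chow and Lang--N\'eron \cite{conrad}. Thus homomorphisms and abelian subvarieties of abelian varieties over a separably closed field are unaffected by field extension. Also, for traceless $A$, the group $A(K)$ is finitely generated and the N\'eron--Tate height is positive definite on $A(K)\otimes\mathbb{R}$. Abelian subvarieties and quotients of a traceless abelian variety are traceless.

\subsection{The fields $F$ and $F_0$}

Each of Propositions \ref{multprop}--\ref{canprop} asserts an inequality $f_M(x)\leq\ve h(x)+C(d(x)+1)$, where $f_M$ is non-increasing in $M$ and $f_1\leq ch$ outside a proper closed subset. (In the last two, $f_M$ does not depend on $M$. In Proposition \ref{codimprop} we take $X=A$ and $\pi=\mathrm{id}$.) Suppose that the proposition is false. Then the sets
\[
\{x\in X(K^s)\setminus\Sigma : f_M(x)>\ve h(x)+C(d(x)+1)\},
\]
for varying $M$, $C$ and $\Sigma\subsetneq X$, have the finite intersection property. We fix an ultrafilter $\mc{U}$ on $I:=X(K^s)$ containing all of them. We write $x_i$ for the point indexed by $i\in I$, and $H_i:=h(x_i)$.

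From now until the end of Section \ref{cansection}, we work with families indexed by $I$, identified when they agree on a member of $\mc{U}$, and we usually omit the index. The symbols $o(H)$ and $O(H)$ refer to limits along $\mc{U}$. By construction,
\[
d(x_i)+1=o(H).
\]
To obtain a contradiction it suffices to show that
\begin{equation}\label{goal}
\lim_{M\to\infty}\ \lim_{\mc{U}}\ f_M(x_i)/H_i=0.
\end{equation}

Let $\mathfrak{M}$ be the set of valuations $w$ of $K^s$ that extend one of the normalized valuations of $K/k$. It carries a measure for which the set of $w$ above a place of a finite extension $K'$, of ramification index $e$, has mass $e/[K':K]$. We denote this measure by $\nu$, and all integrals are taken with respect to it. The height of $a\in K^s$ is $h(a)=\int(-w(a))^+$.

A family of non-negative functions on $\mathfrak{M}$ is called {\bf negligible} if its integral is $o(H)$. We write $f\lesssim g$ if $f-g$ is bounded above by a negligible family, and $f\approx g$ if $f\lesssim g\lesssim f$. Inside the ultrapower of $K^s$ we define
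\[
F:=\{(a_i): d(K(a_i))=o(H)\},\qquad F_0:=\{(a_i)\in F: h(a_i)=o(H)\}.
\]
The function $d$ is monotone, and it is subadditive on composita. Hence these are fields, with $K^s\subseteq F_0\subseteq F$, and any finitely many elements of $F$ lie in a family of finite extensions $K_i/K$ with $d(K_i)=o(H)$. For $a\in F_0^\times$, the function $|w(a)|$ is negligible. The family $(x_i)$ is a point $x\in X(F)$, and it is generic over $K^s$.

\begin{lemma}\label{fieldlemma}
For $a\in F$ and $j\geq0$ we have
\begin{equation}\label{derivative}
w(D^{(j)}a)\gtrsim w(a)-j\qquad\text{and}\qquad w(D^{(j)}a)\gtrsim (j+1)\min\{w(a),0\}.
\end{equation}
Both $F$ and $F_0$ have $p$-basis $t$, and $F_0$ is separably closed.
\end{lemma}

\begin{proof}
Let $a$ lie in a finite separable extension $K'$ of $K$. Let $z$ and $t_v$ be uniformizers of $K'$ and $K$ at the places below $w$. For all but finitely many places $v$ of $K$ we take $t_v=t-t(v)$, which has the same Hasse derivatives as $t$. At the remaining $v$, the derivatives with respect to $t$ are fixed $K$-linear combinations of those of no higher order with respect to $t_v$. So it suffices to treat the latter.

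Put $u:=dt_v/dz$, so that $\int w(u)=d(K')$. Let $\eta(s)$ be the power series without constant term for which $t_v(z+\eta)=t_v+s$. The substitutions $\eta=u\eta'$ and $s=u^2s'$ show that $\eta'$ is a power series in $s'$ with integral coefficients. Hence the coefficient of $s^j$ in any power of $\eta$ has valuation at least $-2jw(u)$. By the chain rule,
\[
w(D_{t_v}^{(j)}a)\geq \min_{l\leq j}w(D_z^{(l)}a)-2jw(u).
\]
Now $w(D_z^{(l)}a)\geq w(a)-lw(z)$ with $w(z)\leq1$, and $D_z^{(l)}$ preserves integrality. Moreover $w(a)\leq -w(z)$ whenever $w(a)<0$. This proves \eqref{derivative}.

Each $K_i$ has $p$-basis $t$, and hence so does $F$. By \eqref{derivative}, the field $F_0$ is stable under the $D^{(j)}$. If $a=\sum_{l<p}t^la_l^p$ lies in $F_0$, then the $a_l^p$ are $K$-linear combinations of the $D^{(j)}a$, and so $a_l\in F_0$. Thus $F_0$ has $p$-basis $t$.

Finally, let $f$ be a monic separable polynomial of degree $r$ over $F_0$, with coefficients in a family $K_i$ as above, and let $\alpha$ be a root of $f$ in the ultrapower. Let $\theta(w)\geq0$ be the largest order of a pole of a coefficient of $f$ at $w$. Then $\theta$ is negligible and $w(\alpha)\geq-\theta$. After scaling $\alpha$ to be integral at $w$, we see that the different of $K_i(\alpha)/K_i$ has valuation at most $w(f'(\alpha))+(r-1)\theta$. By the product formula, $d(K_i(\alpha))\leq d(K_i)+(r-1)\int\theta=o(H)$. Hence $\alpha\in F_0$.
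\end{proof}

\subsection{Local heights}

Let $Y\subseteq\mathbb{P}^N$ be an integral projective scheme over $F_0$, and let $Z$ be the closed subscheme cut out by forms $f_1,\dots,f_r$. For $y=(y_0:\dots:y_N)\in Y(F)\setminus Z$ we define a family of functions on $\mathfrak{M}$ by
\[
\gl_Z(y):=\Big(\min_j\big\{w(f_j(y))-\deg f_j\cdot\min_l w(y_l)\big\}\Big)^+.
\]
The standard properties of heights and local heights \cite{silvermanlocal} are consequences of finitely many polynomial identities. Here those identities have coefficients in $F_0$, so the usual bounded errors become negligible ones. Thus heights attached to line bundles on $Y$ are defined, additive and functorial up to $o(H)$, and we have the following.
\begin{enumerate}
\item[(L1)] Up to $\approx$, the family $\gl_Z$ is independent of choices and compatible with pull-back by morphisms over $F_0$.
\item[(L2)] Up to $\approx$, sums and products of ideals correspond to minima and sums of local heights, and $\gl_\emptyset\approx0$. If $Z\subseteq Z'$ then $\gl_Z\lesssim\gl_{Z'}$. If the inclusion holds only for the supports, then $\gl_Z\lesssim c\gl_{Z'}$.
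\item[(L3)] If $Z$ is a Cartier divisor, then $\int\gl_Z(y)=h_{\mc{O}(Z)}(y)+o(H)$.
\item[(L4)] Let $U\ni y$ be an affine open subset, with complement $U^c$. For $a\in\mc{O}(U)$ we have $w(a(y))\gtrsim-c\gl_{U^c}(y)$. If $a_1,\dots,a_r$ generate the ideal of $Z\cap U$, then $|\gl_Z(y)-\min_jw(a_j(y))|\lesssim c\gl_{U^c}(y)$.
\item[(L5)] If $y\in Y(F_0)$, then $\gl_Z(y)$ is negligible.
\end{enumerate}
The exponent of the different at a place of ramification index $e$ is at least $e-1$. For $W\subsetneq X$ defined over $K$ and for fixed $M$, it follows that
\begin{equation}\label{dictionary}
h_W(x)=\int\gl_W(x)+o(H),\qquad N_W^{(M)}(x)=\int\min\{\gl_W(x),M\}+o(H).
\end{equation}
It also follows that the set of $w$ that ramify in a family $K_i$ has measure at most $2d(K_i)$.

We say that a property holds {\bf almost everywhere} if it holds outside a family of sets of measure $o(H)$. By the last observation, local heights and valuations of elements of $F^\times$ are integers almost everywhere. Consequently, for integer combinations of such functions, $f\lesssim g$ implies that $f\leq g$ almost everywhere.

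\subsection{Jets}

For a quasi-projective scheme $Y$ over $F_0$, put
\[
R_nY:=\Res_{F_0/F_0^q}Y,\qquad J_nY:=R_nY\otimes_{F_0^q}F_0.
\]
For an $F_0$-algebra $\Lambda$ we have $F_0\otimes_{F_0^q}\Lambda=\Lambda[s]/(s^q)$, with $s=t\otimes1-1\otimes t$. So $J_nY(\Lambda)=Y(\Lambda[s]/(s^q))$, and there are truncation maps $J_{n+1}Y\to J_nY\to Y$. If $E\supseteq F_0$ has $p$-basis $t$, then the equality $Y(E)=R_nY(E^q)$ defines a map $\nabla_n:Y(E)\to J_nY(E)$, which is a section of the truncation.

Suppose that $Y$ is affine. Each $a\in\mc{O}(Y)$ may be written as $\sum_{l<q}t^la_l$ with $a_l\in\mc{O}(R_nY)$, and for $j<q$ we put
\[
a^{(j)}:=\sum_{l<q} D^{(j)}(t^l)\,a_l\in\mc{O}(J_nY),\qquad\text{so that}\qquad a^{(j)}(\nabla_ny)=D^{(j)}(a(y)).
\]
As $a$ runs through generators of $\mc{O}(Y)$ (resp.\ of the ideal of a closed subscheme $W$), the $a^{(j)}$ generate $\mc{O}(J_nY)$ (resp.\ the ideal of $J_nW$). For $l<q$, the operator $1\otimes D^{(l)}$ on $\mc{O}(J_nY)$ sends $a^{(j)}$ to $\binom{j+l}{l}a^{(j+l)}$, where the binomial coefficient vanishes if $j+l\geq q$. These operators are therefore compatible as $n$ grows.

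Now let $B$ be a traceless abelian variety over $K^s$, viewed over $F_0$. The truncation $J_nB\to B$ is surjective with affine kernel. This kernel is killed by $q$, because $[p]$ is given on the formal group by power series in the $p$-th powers of the coordinates. It follows that
\[
B_n:=[q]R_nB
\]
is an abelian variety over $F_0^q$, that truncation induces an isogeny $\varphi_n:B_n\otimes F_0\to B$, and that $V_n:=R_nB/B_n$ is affine. For $E$ as above, we let $\mu_n:B(E)\to V_n(E^q)$ be the quotient map.

\begin{lemma}\label{tracelemma}
If $E\supseteq K^s$ is separably closed with $p$-basis $t$, then no abelian variety over $E^{p^\infty}:=\bigcap_nE^{p^n}$ admits a non-zero homomorphism to $B$ over $\ol{E}$. If $B\neq0$, then $\deg\varphi_n\to\infty$.
\end{lemma}

\begin{proof}
The field $E^{p^\infty}$ is algebraically closed and does not contain $t$. So it is algebraically independent of $\ol{K}$ over $k$. Suppose that a non-zero homomorphism exists. Spread its source out over a $k$-variety $S$, and spread the homomorphism out over a variety dominating $S_{\ol{K}}$. Specializing above a general point of $S(k)$ contradicts the assumption that $B$ is traceless.

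Truncation maps $B_{n+1}\otimes F_0$ onto $B_n\otimes F_0$. If $\deg\varphi_n$ is bounded, then these maps are isomorphisms for large $n$. Fix a polarization of their common value. It descends to every such $B_n$, since $F_0^q$ is separably closed. The corresponding point of the coarse moduli scheme of polarized abelian varieties is then rational over $F_0^{p^\infty}$. So $B$ is isogenous over $\ol{F}_0$ to an abelian variety over $F_0^{p^\infty}$, and the first assertion gives $B=0$.
\end{proof}

\begin{lemma}\label{maninlemma}
For each $Q\in B(F)$ and each $n$, we have $\mu_n(Q)\in V_n(F_0^q)$.
\end{lemma}

\begin{proof}
Embed $B$ in projective space. At each $w$, the point $Q$ has integral coordinates in one of the standard affine charts. Above that chart, a regular function $a$ on $V_n$ is a polynomial over $F_0$ in the jets of the coordinates. By \eqref{derivative} we get $w(a(\mu_nQ))\gtrsim0$. Hence $a(\mu_nQ)\in F_0\cap F^q=F_0^q$.
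\end{proof}

Given $Q\in B(F)$, we let $T_n\subseteq R_nB$ be the fiber above $\mu_n(Q)$, and we put $T_n':=T_n\otimes F_0$. By Lemma \ref{maninlemma}, $T_n$ is a torsor under $B_n$ over the separably closed field $F_0^q$, so it is isomorphic to $B_n$. We have
\[
\nabla_nQ\in T_n(F^q).
\]
We denote the truncation $T_n'\to B$ by $\varphi_n$ as well. It is an isogeny up to translation.

\subsection{Cosets}

The one deep result that we use is the following theorem of Hrushovski.

\begin{theorem}\label{hrushovskithm}
Let $E$ be a sufficiently saturated separably closed field with $[E:E^p]=p$. Let $B$ be an abelian variety over $E$ to which no abelian variety over $E^{p^\infty}$ admits a non-zero homomorphism over $\ol{E}$, and put $B^\sharp:=\bigcap_jp^jB(E)$. Then, for every closed subset $Y\subseteq B$, the Zariski closure of $Y(E)\cap B^\sharp$ is a finite union of translates of abelian subvarieties.
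\end{theorem}

This is the geometric form of the fact, proved in \cite{hrushovski}, that $B^\sharp$ is one-based (see also \cite[Section 2]{bbp}). By \cite{hrushovskipillay}, the relatively definable subsets of such a group are Boolean combinations of cosets.

\begin{lemma}\label{cosetlemma}
Let $B$ be a traceless abelian variety over $K^s$, and let $E\supseteq F_0$ be a field with $p$-basis $t$. Suppose that $\xi\in B(E)$ satisfies $\mu_n(\xi)\in V_n(F_0^q)$ for all $n$. Then the closure of $\xi$ in $B_{F_0}$ has the form $b+B'$, where $b\in B(F_0)$ and $B'$ is an abelian subvariety defined over $K^s$.
\end{lemma}

\begin{proof}
We may enlarge $E$ so that it is separably closed, sufficiently saturated and strongly homogeneous. An extension of separably closed fields with the same finite $p$-basis is elementary. Hence the fixed field of $\mathrm{Aut}(E/F_0)$ is $F_0$.

Given $j$, take $n\geq2j\dim B$. The fiber of $R_nB$ above $\mu_n(\xi)$ is smooth over $F_0^q$, so it contains a point $\gamma_j\in B(F_0)$. Then $\xi-\gamma_j\in\varphi_n(B_n(E^q))$. A preimage under $[p^j]$ of a point of $B_n(E^q)$ is defined over a purely inseparable extension of $E^q$ of degree at most $q$, and so it is defined over $E$. Therefore $\xi\in\gamma_j+p^jB(E)$. This shows that the set
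\[
\xi+B^\sharp=\bigcap_j\big(\gamma_j+p^jB(E)\big)
\]
is stable under $\mathrm{Aut}(E/F_0)$.

Let $Y$ be the closure of $\xi$ in $B_{F_0}$. Since $E/F_0$ is a regular extension, $Y_E$ is integral. The closure in $B_E$ of $Y(E)\cap(\xi+B^\sharp)$ is stable under $\mathrm{Aut}(E/F_0)$, so it is defined over $F_0$. It contains $\xi$, and hence equals $Y_E$. By Lemma \ref{tracelemma} and Theorem \ref{hrushovskithm}, we have $Y_E=\xi+B'$ for an abelian subvariety $B'$. In particular $Y$ is smooth, so it has a point $b$ over $F_0$.
\end{proof}

Applying Lemmas \ref{maninlemma} and \ref{cosetlemma} to $\pi(x)\in A(F)$, we see that its closure in $A_{F_0}$ is a coset $b+B$. We put $Q:=\pi(x)-b$. The pair $(B,Q)$ is then admissible in the following sense.

\begin{definition}
A pair $(B,Q)$ is {\bf admissible} if $B$ is a traceless abelian variety over $K^s$, and $Q\in B(F)$ is generic over $F_0$ and has height $O(H)$.
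\end{definition}

Let $X':=\pi(X)$, viewed over $K^s$. Since $\pi(x)+B\subseteq X'$ and $\pi(x)$ is generic in $X'$, the variety $X'$ is stable under translation by $B$. It is thus a $B$-torsor over its image $X''\subseteq A/B$. The image $\ol{b}\in X''(F_0)$ of $b$ is generic over $K^s$, and $b+B$ is the fiber above it. Therefore, for every closed subset $Z\subseteq X'$ defined over $K^s$,
\begin{equation}\label{codimension}
\operatorname{codim}\big(Z\cap(b+B),\,b+B\big)\geq\operatorname{codim}(Z,X').
\end{equation}

\section{Proof of Proposition \ref{multprop}}

For an admissible pair $(B,Q)$ and a closed subscheme $W\subsetneq B_{F_0}$, define
\[
\tau(W):=\lim_{M\to\infty}\ \lim_{\mc{U}}\ \frac1H\int\big(\gl_W(Q)-M\big)^+.
\]

\begin{lemma}\label{multlemma}
For every admissible pair and every $W\subsetneq B_{F_0}$, we have $\tau(W)=0$.
\end{lemma}

This lemma implies Proposition \ref{multprop}. Indeed, let $W\subsetneq X$, and let $W_1$ be its scheme-theoretic image in $X'$. Since $\pi$ is generically finite, $W_1\neq X'$. We have $\gl_W(x)\lesssim\gl_{(W_1-b)\cap B}(Q)$, so \eqref{goal} follows from \eqref{dictionary} and the lemma.

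We now turn to the proof of Lemma \ref{multlemma}. Put
\[
Z_n:=T_n'\cap J_nW.
\]
This is the base change to $F_0$ of a closed subscheme of $T_n$.

\begin{lemma}\label{jetlemma}
We have $\gl_W(Q)\lesssim\gl_{Z_n}(\nabla_nQ)+q$.
\end{lemma}

\begin{proof}
Cover $B$ by finitely many affine open sets $U$. By (L2), the minimum of the $\gl_{U^c}(Q)$ is negligible, and at each $w$ we use a chart attaining this minimum. The set $\varphi_n^{-1}U$ is affine. If $a_1,\dots,a_r$ generate the ideal of $W$ on $U$, then the $a_l^{(j)}$ with $j<q$ generate the ideal of $Z_n$ on $\varphi_n^{-1}U$. The lemma now follows from (L4) and the first inequality in \eqref{derivative}.
\end{proof}

The closed sets $\varphi_n(Z_n)\subseteq W$ decrease with $n$. Let $W'$ be their eventual value.

\begin{lemma}\label{stablelemma}
Each irreducible component of $W'$ has the form $b'+B'$, where $b'\in B(F_0)$ and $B'\subsetneq B$ is an abelian subvariety over $K^s$.
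\end{lemma}

\begin{proof}
Let $\eta$ be the generic point of a component, and let $U\subseteq B$ be an affine neighborhood of $\eta$. Put
\[
\Lambda:=\varinjlim_n\mc{O}(Z_n\cap\varphi_n^{-1}U).
\]
Since $Z_n$ descends to $F_0^q$, its ideal is stable under $1\otimes D^{(j)}$ for $j<q$. So $\Lambda$ carries an iterative Hasse derivation $(D^{(j)})$ extending that of $F_0$.

The fibers of the $Z_n$ above $\eta$ are finite and non-empty, so some prime of $\Lambda$ lies above $\eta$. Let $\mathfrak{p}$ be a minimal prime contained in it. The image of $\mathfrak{p}$ in $B$ lies in $W'$ and specializes to $\eta$, and hence equals $\eta$. The kernel of the ring homomorphism
\[
\Lambda\longrightarrow(\Lambda/\mathfrak{p})[[s]],\qquad a\longmapsto\sum_jD^{(j)}(a)s^j,
\]
is a prime contained in $\mathfrak{p}$, so it equals $\mathfrak{p}$. Thus $\mathfrak{p}$ is stable under all the $D^{(j)}$, and they pass to the fraction field of $\Lambda/\mathfrak{p}$.

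By \cite[Section 2]{ziegler}, a field with an iterative Hasse derivation embeds in one, say $E$, in which the kernel of $D^{(1)}$ is $E^p$. Here $E$ has $p$-basis $t$, and the $D^{(j)}$ are the Hasse derivatives with respect to $t$. The map $\Lambda\to E$ defines a point $\xi\in B(E)$ above $\eta$ with $\nabla_n\xi\in T_n'(E)$ for all $n$. Hence $\mu_n(\xi)=\mu_n(Q)$, and Lemma \ref{cosetlemma} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{multlemma}]
First suppose that $W=\{0\}$, so that $g:=\dim B\geq1$. Then $Z_n$ is either empty or a single reduced $F_0$-point. Let $L$ be an ample line bundle on $B$ and let $r\geq1$. By Lemma \ref{tracelemma} we may choose $n$ with $\deg\varphi_n>r^g$. By the Riemann--Roch theorem, $h^0(T_n',\varphi_n^*L)\geq\deg\varphi_n$. Vanishing to order $r$ at a rational point imposes at most $r^g$ conditions, so some non-zero section of $\varphi_n^*L$ vanishes to order $r$ along $Z_n$. It does not vanish at the generic point $\nabla_nQ$. By Lemma \ref{jetlemma}, (L2) and (L3),
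\[
\int\big(\gl_{\{0\}}(Q)-q\big)^+\leq\frac{h_L(Q)}{r}+o(H).
\]
Since $r$ is arbitrary, $\tau(\{0\})=0$.

Next let $W=b'+B'$ as in Lemma \ref{stablelemma}. The image of $Q-b'$ in $B/B'$ forms an admissible pair with $B/B'$. By (L1) and the previous case, $\tau(W)=0$.

For general $W$, let $W_1,\dots,W_m$ be the components of $W'$, and choose $n$ with $\varphi_n(Z_n)=W'$. Lemma \ref{jetlemma} and (L2) give
\[
\gl_W(Q)\lesssim q+c\sum_l\gl_{W_l}(Q).
\]
Hence $\tau(W)\leq c\sum_l\tau(W_l)$, which is zero by Lemma \ref{stablelemma}.
\end{proof}

\section{Proof of Proposition \ref{codimprop}}

In view of \eqref{dictionary} and \eqref{codimension}, it suffices to prove the following lemma.

\begin{lemma}\label{codimlemma}
Let $(B,Q)$ be admissible, and let $Z\subseteq B_{F_0}$ be a closed subscheme of codimension at least two. Then $\gl_Z(Q)$ is negligible.
\end{lemma}

We will need a bound for the sections of a line bundle on a scheme that may fail to be geometrically reduced.

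\begin{lemma}\label{hilbertlemma}
Let $Y$ be an integral projective scheme of dimension $e$ over a field, and let $\mc{N}$ be a very ample line bundle on $Y$. Then $h^0(Y,\mc{N}^m)\leq(\mc{N}^e\cdot Y)\binom{m+e}{e}$ for all $m\geq0$.
\end{lemma}

\begin{proof}
This is clear for $e=0$. For $e\geq1$, let $Y_1$ be the generic hyperplane section, defined over a purely transcendental extension of the ground field. It is a localization of a projective bundle over $Y$, so it is integral, and it has the same degree as $Y$. Since $h^0(Y,\mc{N}^{-1})=0$, the restriction sequences give $h^0(Y,\mc{N}^m)\leq\sum_{j=0}^mh^0(Y_1,\mc{N}^j)$. We conclude by induction on $e$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{codimlemma}]
By (L2) we may assume that $Z$ is integral, of dimension $e\leq g-2$, where $g=\dim B$. Fix $n$ and put $\delta:=\deg\varphi_n$. Let $L$ be the cube of an ample line bundle on $B$. The Picard scheme of $T_n$ is smooth over the separably closed field $F_0^q$, so each of its components has a rational point. Hence there is a very ample line bundle $\mc{N}$ on $T_n$ whose base change to $T_n'$ is algebraically equivalent to $\varphi_n^*L$.

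The difference between these two bundles is numerically trivial, so adding any integer multiple of it to $\varphi_n^*L$ gives an ample class. Since $h_L(Q)=O(H)$, this implies that
\begin{equation}\label{sameheight}
h_{\mc{N}}(\nabla_nQ)=h_L(Q)+o(H).
\end{equation}

Let $Z':=(\varphi_n^{-1}Z)_{\mathrm{red}}\subseteq T_n'$. It has pure dimension $e$, and its degree with respect to $\mc{N}$ is at most $\delta\,(L^e\cdot Z)$. Consider the $F_0^q$-linear restriction map
\[
H^0(T_n,\mc{N}^m)\longrightarrow H^0(Z',\mc{N}^m).
\]
Its source has dimension at least $\delta m^g$, by the Riemann--Roch theorem. Since $[F_0:F_0^q]=q$, Lemma \ref{hilbertlemma} shows that its target has dimension at most $c_1q\delta m^{g-2}$, with $c_1$ independent of $n$. So the map has a non-zero kernel for some $m\leq c_2\sqrt{q}$, with $c_2$ independent of $n$. Let $\Delta\subseteq T_n$ be the divisor of a non-zero element of the kernel.

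The point $\nabla_nQ$ is generic, so it does not lie on $\Delta$. By (L1) and (L2),
\[
\gl_Z(Q)\lesssim c\,\gl_\Delta(\nabla_nQ).
\]
Now $\Delta$ is defined over $F_0^q$ and $\nabla_nQ$ has coordinates in $F^q$. Therefore $\gl_\Delta(\nabla_nQ)$, computed with equations over $F_0^q$, is almost everywhere an integer multiple of $q$. By considering separately the places where it is zero and those where it is not, we obtain
\[
\min\{\gl_Z(Q),1\}\lesssim\frac1q\,\gl_\Delta(\nabla_nQ).
\]
Together with (L3) and \eqref{sameheight}, this gives
\[
\int\min\{\gl_Z(Q),1\}\leq\frac{c_2}{\sqrt{q}}\,h_L(Q)+o(H).
\]
Since $n$ is arbitrary, the left-hand side is $o(H)$. Finally, for every $M$ we have
\[
\gl_Z(Q)\leq M\min\{\gl_Z(Q),1\}+\big(\gl_Z(Q)-M\big)^+,
\]
and so Lemma \ref{multlemma} shows that $\int\gl_Z(Q)=o(H)$.
\end{proof}

\section{Proof of Proposition \ref{canprop}}\label{cansection}

By a {\bf cover} of a smooth variety $T$ we mean a finite, surjective, generically \'etale morphism $Y\to T$ with $Y$ normal and integral. A prime divisor of $Y$ is {\bf ramified} if the morphism is not \'etale at its generic point. We reduce Proposition \ref{canprop} to two lemmas. The first says that ramification survives inseparable base change.

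\begin{lemma}\label{basechangelemma}
Let $Y\to T$ be a cover. Let $T'\to T$ be either an extension of the ground field or, up to translation, an isogeny of abelian varieties. Let $Y'$ be the normalization of an irreducible component of $Y\times_TT'$. Then the preimage in $Y'$ of a ramified prime divisor of $Y$ is a union of prime divisors that are ramified over $T'$.
\end{lemma}

The second is the main step.

\begin{lemma}\label{ramlemma}
Let $(B,Q)$ be admissible, let $\rho:Y\to B_{F_0}$ be a cover, and let $y\in Y(F)$ satisfy $\rho(y)=Q$. Then $\gl_R(y)$ is negligible for every ramified prime divisor $R$ of $Y$.
\end{lemma}

We first deduce the proposition, working over $K^s$ and using the notation at the end of Section \ref{prelim}. Choose a smooth dense open subset of $X''$ with trivial canonical bundle. Its preimage in $X'$ is a $B$-torsor over it, so it too is smooth with trivial canonical bundle. Since $X\to X'$ is generically \'etale, a generator of this bundle pulls back to a non-zero rational top form on $X$. Let $\Gamma$ be a prime divisor occurring in the divisor of this form. Either $\Gamma$ does not dominate $X''$, or $X\to X'$ is not \'etale at the generic point of $\Gamma$. To prove \eqref{goal}, it suffices to show that $\gl_\Gamma(x)$ is negligible.

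\smallskip
\noindent\emph{Case: $\Gamma$ does not dominate $X''$.} The image $\ol{b}$ of $x$ lies in $X''(F_0)$, so the claim follows from (L1), (L2) and (L5).

\smallskip
\noindent\emph{Case: $\pi(\Gamma)$ has codimension at least two in $X'$.} The claim follows from \eqref{codimension} and Lemma \ref{codimlemma}.

\smallskip
\noindent\emph{Case: $\pi(\Gamma)$ is a divisor that dominates $X''$.} Let $X_1$ be the normalization of $X'$ in the function field of $X$. The birational morphism $X\to X_1$ is an isomorphism at the generic point of $\Gamma$. The generic fiber of $X_1\to X''$ is a cover of the generic fiber of $X'\to X''$, and the image of $\Gamma$ defines a ramified prime divisor on it. Extend the ground field to $F_0$ by means of $\ol{b}$, and normalize the component containing the image of $x$. This gives a cover $Y$ of $b+B\cong B_{F_0}$ and a point $y\in Y(F)$ above $Q$. By Lemma \ref{basechangelemma}, we have $\gl_\Gamma(x)\lesssim c\sum_R\gl_R(y)$, where $R$ runs through the ramified prime divisors of $Y$. The claim follows from Lemma \ref{ramlemma}.

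\smallskip
It remains to prove the two lemmas.

\subsection{Proof of Lemma \ref{basechangelemma}}

Define the local degree of a finite, generically \'etale morphism at a point to be the generic rank of the strict henselization at that point over the strict henselization at its image. For a cover, the local degree is one exactly at the \'etale points. It is preserved under the base change from $T$ to $T'$.

The scheme $Y\times_TT'$ is geometrically unibranch. For an extension of the ground field this is \cite[6.15.6]{ega}. For an isogeny it holds because an isogeny is the composite of a universal homeomorphism and an \'etale map. So $Y'$ is universally homeomorphic to a connected component of $Y\times_TT'$, and has the same local degrees. Finally, $T'\to T$ is flat, so each component of the preimage of a prime divisor is a divisor dominating it. The lemma follows. \qed

\subsection{Proof of Lemma \ref{ramlemma}}

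Let $\Delta:=\rho(R)$, and let $f$ be a local equation for $\Delta$ at its generic point. The discriminant of $\rho$ at that point is $(f^r)$ for some $r\geq1$. Put
\[
\Omega:=\{w\in\mathfrak{M}:\gl_R(y)>0\}.
\]
We claim that, for every $n$,
\begin{equation}\label{claim}
\gl_\Delta(Q)\geq q/r\quad\text{almost everywhere on }\Omega.
\end{equation}
Granting this, we have $\nu(\Omega)\leq(r/q)\int\gl_\Delta(Q)+o(H)$ for every $n$, and so $\nu(\Omega)=o(H)$. Since $\gl_R(y)\lesssim c\gl_\Delta(Q)$, it follows that
\[
\int\gl_R(y)\leq cM\nu(\Omega)+c\int\big(\gl_\Delta(Q)-M\big)^++o(H)
\]
for every $M$. Lemma \ref{multlemma} then completes the proof.

To prove \eqref{claim}, we descend the cover to $F_0^q$. The subfields
\[
E^\flat:=F_0^q(\nabla_nQ)\subseteq F^q,\qquad E:=F_0(\nabla_nQ)\subseteq F
\]
are the function fields of $T_n$ and $T_n'$. The field $G:=E(y)$ is finite and separable over $E$. Put $G^\flat:=E^\flat G^q\subseteq F^q$. Since $E^q\subseteq E^\flat$, the field $G^\flat$ is finite and separable over $E^\flat$. By separability we also have $G=EG^q=F_0G^\flat$, and hence
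\[
G=\bigoplus_{l<q}t^lG^\flat.
\]

Let $\wt{Y}$ be the normalization of $T_n'$ in $G$, and let $\wt{y}\in\wt{Y}(F)$ be the point given by the inclusion $G\subseteq F$. By Lemma \ref{basechangelemma}, the preimage of $R$ in $\wt{Y}$ is a union of prime divisors ramified over $T_n'$. Let $\wt{R}$ be one of them. By (L2), it suffices to prove \eqref{claim} with $\Omega$ replaced by $\wt{\Omega}:=\{w:\gl_{\wt{R}}(\wt{y})>0\}$.

Let $O\subseteq G$ be the valuation ring of $\wt{R}$, with maximal ideal $\mathfrak{m}$. Let $U\subseteq\wt{Y}$ be an affine open set that meets $\wt{R}$. Then $\wt{R}\cap U^c$ has codimension at least two, and so does its image in $B$. By Lemma \ref{codimlemma} and (L2), the family $\min\{\gl_{\wt{R}}(\wt{y}),\gl_{U^c}(\wt{y})\}$ is negligible. Hence $\gl_{U^c}(\wt{y})=0$ almost everywhere on $\wt{\Omega}$. Applying (L4) with $U$ sufficiently small, we find that each of the following holds almost everywhere on $\wt{\Omega}$:
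\begin{equation}\label{generic}
w(a)\geq0\ \text{ for a given }a\in O,\qquad w(a)>0\ \text{ for a given }a\in\mathfrak{m},\qquad w(f)=\gl_\Delta(Q).
\end{equation}
Put $O^\flat:=O\cap G^\flat$, so that $\bigoplus_{l<q}t^lO^\flat\subseteq O$. We distinguish two cases.

\smallskip
\noindent\emph{Case: $O\neq\bigoplus_lt^lO^\flat$.} Choose $a=\sum_lt^la_l\in O$ with all $a_l\in G^\flat$ and some $a_j\notin O^\flat$. Then $a_j^{-1}\in\mathfrak{m}$. By \eqref{generic}, we have $w(a)\geq0$ and $w(a_j)<0$ almost everywhere on $\wt{\Omega}$.

On the other hand, the $a_l$ lie in $K_i^q$ for a family $K_i$ with $d(K_i)=o(H)$. At almost every $w$, a translate of $t$ by an element of $k$ is a uniformizer of $K_i$. For such $w$, the valuation ring $O_w$ of $K_i$ equals $\bigoplus_{l<q}t^lO_w^q$, so $w(a)\geq0$ forces $w(a_j)\geq0$. Hence $\nu(\wt{\Omega})=o(H)$, and there is nothing more to prove.

\smallskip
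\noindent\emph{Case: $O=\bigoplus_lt^lO^\flat$.} The rings $\mathfrak{o}:=O\cap E$ and $\mathfrak{o}^\flat:=O\cap E^\flat$ are the local rings of prime divisors on $T_n'$ and $T_n$. Since $F_0/F_0^q$ is purely inseparable, $\mathfrak{o}=\mathfrak{o}^\flat\otimes_{F_0^q}F_0$. So in this case $O=O^\flat\otimes_{\mathfrak{o}^\flat}\mathfrak{o}$, and the same holds for the completions.

As $O$ is not \'etale over $\mathfrak{o}$, the ring $O^\flat$ is not \'etale over $\mathfrak{o}^\flat$. Hence a uniformizer $\varpi$ of $\mathfrak{o}^\flat$ divides the discriminant of $\widehat{O}^\flat$ over $\widehat{\mathfrak{o}}^\flat$, which is also the discriminant of $\widehat{O}$ over $\widehat{\mathfrak{o}}$. Now $\widehat{O}$ is a direct factor of the normalization of $\rho_*\mc{O}_Y\otimes\widehat{\mathfrak{o}}$, so its discriminant divides $f^r$. Therefore $f^r/\varpi\in O$.

By \eqref{generic}, we have $r\gl_\Delta(Q)\geq w(\varpi)>0$ almost everywhere on $\wt{\Omega}$. But $\varpi\in F^q$, so $w(\varpi)$ is almost everywhere a multiple of $q$. This proves \eqref{claim}, and with it Lemma \ref{ramlemma}. \qed

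\section{Proof of Theorem \ref{levelonethm}}

For $\gamma\in A(K)$, let $\psi_\gamma$ denote the morphism $Q\mapsto\gamma+pQ$.

Assume (b). Since $A(K)/pA(K)$ is finite, we may fix $\gamma$ and consider only the points $P=\psi_\gamma(Q)$ with $Q\in A(K)$. Spread $A$ out to an abelian scheme $\mc{A}$ over a dense open subset $\mc{C}^\circ\subseteq\mc{C}$, and spread $D$ out to a divisor $\mc{D}$ that is flat over $\mc{C}^\circ$. Then $\psi_\gamma^*\mc{D}$ is a reduced divisor on the smooth $k$-variety $\mc{A}$. Since $k$ is perfect, its singular locus $\mc{Z}$ has codimension at least two in $\mc{A}$. Let $Z$ be the generic fiber of $\mc{Z}$.

Suppose that $P$ meets $\mc{D}$ with multiplicity at least two at $v\in\mc{C}^\circ$, and consider a local equation for $\psi_\gamma^*\mc{D}$ at $Q(v)$. Its differential vanishes on the tangent line to the section $Q$. It also vanishes on the tangent space to the fiber, because $d[p]=0$ there. Hence $Q(v)\in\mc{Z}$. For every $M$ and for $Q$ outside $\psi_\gamma^{-1}D$, it follows that
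\[
h_D(P)-N_D^{(1)}(P)\leq\big(h_D(P)-N_D^{(M)}(P)\big)+MN_Z^{(1)}(Q)+O(1).
\]
Since $h(Q)=O(h(P))$, Propositions \ref{multprop} and \ref{codimprop} give (a).

Conversely, suppose that $\psi_\gamma^*D\geq2D'$ for some $\gamma$ and some effective divisor $D'\neq0$. For $P=\psi_\gamma(Q)\notin D$ we then have
\[
h_D(P)-N_D^{(1)}(P)\geq h_{D'}(Q)-O(1).
\]
A multiple of $D'$ is numerically equivalent to the pull-back of an ample class from a non-zero quotient of $A$. The image of $A(K)$ in this quotient is infinite, so the quadratic part of $h_{D'}$ is a non-zero, positive semi-definite form on $A(K)\otimes\mathbb{R}$. Hence there is a non-empty open cone in $A(K)\otimes\mathbb{R}$ in which all points $Q$ of large height satisfy $h_{D'}(Q)\geq c\,h(P)$.

For any bound, the points of this cone whose height exceeds the bound include a translate of each finite subset of $A(K)$. If a closed set $\Sigma$ contains them, then the sets $\Sigma-a$, for $a\in A(K)$, have the finite intersection property. They therefore have a common point, and the density of $A(K)$ gives $\Sigma=A$. Thus (a) fails for $\ve<c$. \qed

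\begin{thebibliography}{99}

\bibitem{bbp} F. Benoist, E. Bouscaren and A. Pillay, \emph{On function field Mordell--Lang and Manin--Mumford}, J. Math. Log. \textbf{16} (2016). Available at {\tt arXiv:1404.6710}.

\bibitem{bombieri} E. Bombieri, \emph{Counting points on curves over finite fields (d'apr\`es S. A. Stepanov)}, S\'eminaire Bourbaki 1972/73, Exp. 430.

\bibitem{buium} A. Buium, \emph{The $abc$ theorem for abelian varieties}, Internat. Math. Res. Notices (1994), no. 5, 219--233.

\bibitem{buiumvoloch} A. Buium and J. F. Voloch, \emph{Lang's conjecture in characteristic $p$: an explicit bound}, Compositio Math. \textbf{103} (1996), 1--6.

\bibitem{conrad} B. Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math. \textbf{52} (2006), 37--108.

\bibitem{gaobl} G. Gao, \emph{A complete proof of the geometric Bombieri--Lang conjecture for ramified covers of abelian varieties}, preprint (2025). Available at {\tt arXiv:2511.17010}.

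\bibitem{gaogcd} G. Gao, \emph{GCD and ABC inequalities for abelian varieties over function fields}, preprint (2026). Available at {\tt arXiv:2610.20379}.

\bibitem{ega} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES \textbf{24} (1965).

\bibitem{hrushovski} E. Hrushovski, \emph{The Mordell--Lang conjecture for function fields}, J. Amer. Math. Soc. \textbf{9} (1996), 667--690.

\bibitem{hrushovskipillay} E. Hrushovski and A. Pillay, \emph{Weakly normal groups}, in Logic Colloquium '85, North-Holland, Amsterdam, 1987, 233--244.

\bibitem{kim} M. Kim, \emph{Geometric height inequalities and the Kodaira--Spencer map}, Compositio Math. \textbf{105} (1997), 43--54.

\bibitem{nwy} J. Noguchi, J. Winkelmann and K. Yamanoi, \emph{The second main theorem for holomorphic curves into semi-abelian varieties II}, Forum Math. \textbf{20} (2008), 469--503.

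\bibitem{rossler} D. R\"ossler, \emph{On the Manin--Mumford and Mordell--Lang conjectures in positive characteristic}, Algebra \& Number Theory \textbf{7} (2013), 2039--2057.

\bibitem{scanlon} T. Scanlon, \emph{The $abc$ theorem for commutative algebraic groups in characteristic $p$}, Internat. Math. Res. Notices (1997), no. 18, 881--898.

\bibitem{silvermanlocal} J. H. Silverman, \emph{Arithmetic distance functions and height functions in Diophantine geometry}, Math. Ann. \textbf{279} (1987), 193--216.

\bibitem{silvermaneds} J. H. Silverman, \emph{Common divisors of elliptic divisibility sequences over function fields}, Manuscripta Math. \textbf{114} (2004), 431--446.

\bibitem{silvermangcd} J. H. Silverman, \emph{Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math. \textbf{145} (2005), 333--350.

\bibitem{vojta} P. Vojta, \emph{Diophantine approximations and value distribution theory}, Lecture Notes in Math. \textbf{1239}, Springer, Berlin, 1987.

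\bibitem{vojtaabc} P. Vojta, \emph{A more general $abc$ conjecture}, Internat. Math. Res. Notices (1998), no. 21, 1103--1116.

\bibitem{voloch} J. F. Voloch, \emph{Diophantine approximation on abelian varieties in characteristic $p$}, Amer. J. Math. \textbf{117} (1995), 1089--1095.

\bibitem{xieyuan} J. Xie and X. Yuan, \emph{The geometric Bombieri--Lang conjecture for ramified covers of abelian varieties}. Available at {\tt arXiv:2308.08117}.

\bibitem{yamanoi1} K. Yamanoi, \emph{Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. \textbf{16} (2004), 749--788.

\bibitem{yamanoi2} K. Yamanoi, \emph{Holomorphic curves in algebraic varieties of maximal Albanese dimension}, Internat. J. Math. \textbf{26} (2015), 1541006.

\bibitem{ziegler} M. Ziegler, \emph{Separably closed fields with Hasse derivations}, J. Symbolic Logic \textbf{68} (2003), 311--318.

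\end{thebibliography}

\end{document}
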